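\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\T}{\mathcal{T}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\arsinh}{arsinh}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[A log gas in a stationary external potential]{The sine kernel determinant of a log gas in a stationary external potential}
\author{Claude}
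\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the large $L$ behavior of the sine kernel determinant $\det(I-\gamma K)$ on $L^2(0,L)$ when the constant $\gamma$ is replaced by a stationary ergodic function, for instance a random or quasi-periodic one. No smallness, smoothness or mixing is assumed. The coefficient of $\ln L$ is an explicit function of the two one-sided derivatives of the free energy with respect to the density. In a fixed realization of the potential the number variance is $\pi^{-2}\e^{-\Delta\mu}\ln L$ to leading order, where $\Delta\mu$ is the jump of the chemical potential. Jumps occur only at densities commensurate with the potential, and for smooth quasi-periodic potentials they form a complete devil's staircase. We also obtain the determinant asymptotics in all higher dimensions.
\end{abstract}
\maketitle

\section{Introduction and statement of results}\label{sec:1}

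Let $K_\rho$ be the projection on $L^2(\R)$ with kernel $\frac{\sin\pi\rho(x-y)}{\pi(x-y)}$. We write $\langle\cdot\rangle$ for the expectation in the associated determinantal process, which is the bulk scaling limit of the $\beta=2$ log gas at density $\rho$. An external potential $V$ acting on $(0,L)$ multiplies the partition function by
\begin{equation}\label{e:D}
D_L=\Big\langle\prod_{0<x_j<L}w(x_j)\Big\rangle=\det(I-\gamma K_\rho)\big|_{L^2(0,L)},\qquad w=1-\gamma=\e^{-V}.
\end{equation}
For a constant potential $V=2v$ it is known from \cite{BW,BB} that, as $L\to\infty$,
\begin{equation}\label{e:BW}
\ln D_L=-2v\rho L+\frac{2v^2}{\pi^2}\ln L+\mathcal O(1),
\end{equation}
with an explicit constant term. For $V=+\infty$ one has Dyson's law $\ln D_L\sim-\frac18(\pi\rho L)^2$ instead. Bothner, Deift, Its and Krasovsky \cite{BDIK1,BDIK2} extended \eqref{e:BW} to $v$ growing with $L$ and analyzed the passage between the two laws; see \cite{Az} for growing $v<0$. There are also versions of \eqref{e:BW} for potentials with finitely many steps \cite{BW,Ch}, for slowly varying analytic potentials \cite{KKMST} and for circular $\beta$-ensembles \cite{CMNN}.

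In all these results the potential is nearly constant on the scale of the particle spacing, away from finitely many points. We ask what becomes of \eqref{e:BW} when $V$ varies on that scale everywhere, as it does for a substrate, a quasicrystal or a field of impurities. The periodic case goes back to work on lattice log gases \cite{Ga,Fo,NS} and is related to block Toeplitz determinants \cite{BEV}. To our knowledge the logarithmic term has not been determined for random or quasi-periodic potentials.

Let $(\Omega,\mathbb P)$ be a standard probability space with a jointly measurable, measure preserving, ergodic action $T_x$ of $\R^d$. Until Theorem \ref{theo:4} we take $d=1$. A function $a$ on $\Omega$ defines the stationary field $a(x)=a(T_x\omega)$. We call $w\in L^\infty(\Omega)$ \emph{admissible} if $w\ge0$ and there are $\ell,c>0$ with
\begin{equation}\label{e:thick}
\int_{[0,\ell]^d}w(x)\,\d x\ge c\qquad\text{almost surely.}
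\end{equation}
Every bounded stationary potential gives an admissible weight. So do hard obstacles, $V=+\infty$, which leave free a fixed proportion of each interval of length $\ell$. In that case $D_L$ is the probability that the sine process avoids all obstacles in $(0,L)$. We write $\E$ for the average over $\Omega$, and $o_1(R_L)$ for a random variable $X_L$ with $\E|X_L|=o(R_L)$.

Our main result says that the first term of the expansion determines the second.

\begin{theo}\label{theo:1}
Let $w$ be admissible. For every $\rho>0$ the limit $f(\rho)=-\lim_{L\to\infty}L^{-1}\ln D_L$ exists in $L^1(\Omega)$ and is nonrandom. The function $f$ is convex. Put $\mu_\pm=f'(\rho\pm0)$ and define $\vv\in[0,\infty)\cup\im(0,\frac\pi4)$ by
\begin{equation}\label{e:v}
2\cosh2\vv=\e^{\mu_-}+\e^{-\mu_+}.
\end{equation}
Then there is $\mathfrak f\in L^\infty(\Omega)$ with $\E\,\mathfrak f=f(\rho)$ such that
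\begin{equation}\label{e:main}
\ln D_L=-\int_0^L\mathfrak f(x)\,\d x+\frac{2\vv^2}{\pi^2}\ln L+o_1(\ln L).
\end{equation}
In particular, at every point of differentiability of $f$,
\begin{equation*}
\E\ln D_L=-f(\rho)L+\frac{f'(\rho)^2}{2\pi^2}\ln L+o(\ln L).
\end{equation*}
\end{theo}

For $V=2v$ we have $f=2v\rho$ and recover the two terms in \eqref{e:BW}. At a corner of $f$ the coefficient of $\ln L$ can be negative, which never happens in \eqref{e:BW}.

Next, let the potential act on the whole line. For almost every $\omega$, the sine process reweighted by $\prod_{|x_j|<R}w(x_j)$ converges as $R\to\infty$ to a determinantal process $\langle\cdot\rangle_w$, see Section \ref{sec:31}. Let $N_L$ be its number of points in $(0,L)$.

\begin{theo}\label{theo:2}
Let $w$ be admissible and put $\T=\T(\rho)=\e^{-(\mu_+-\mu_-)}\in(0,1]$. For every $z\in\R$,
\begin{equation}\label{e:count}
\ln\big\langle\e^{z(N_L-\langle N_L\rangle_w)}\big\rangle_w=\frac{2}{\pi^2}\arsinh^2\Big(\sqrt{\T}\sinh\frac z2\Big)\ln L+o_1(\ln L).
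\end{equation}
Moreover $\Var_wN_L=\frac{\T}{\pi^2}\ln L+o_1(\ln L)$.
\end{theo}

Thus the Dyson--Mehta variance $\pi^{-2}\ln L$ survives in a potential of any strength, unless the chemical potential jumps. To locate the jumps, let $\HH=L^2(\Omega)$ and let $\sE$ be the spectral measure of the translations,
\begin{equation*}
a\circ T_x=\int\e^{\im q\cdot x}\,\sE(\d q)\,a,\qquad a\in\HH.
\end{equation*}
Its atoms form a countable group $\mathcal M$, the frequency module of the medium. For a bounded Borel set $S\not\ni0$ introduce the prediction error (cf. \cite{HL})
\begin{equation}\label{e:h}
h_w(S)=\min\big\{\E\big(w|1+\phi|^2\big):\ \phi\in\sE(S)\HH\big\}.
\end{equation}

\begin{theo}\label{theo:3}
Let $w$ be admissible.
\begin{enumerate}
\item[(a)] We have $\mu_-=-\ln h_w\big((0,2\pi\rho)\big)$ and $\mu_+=-\ln h_w\big((0,2\pi\rho]\big)$. Hence $\T(\rho)=1$ unless $2\pi\rho\in\mathcal M$. For a weakly mixing medium, $\T(\rho)=1$ for all $\rho$.
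\item[(b)] If $V$ is bounded, then $\mu_\pm\to-\ln\E\,\e^{-V}$ as $\rho\downarrow0$ and $\mu_\pm\to\E V$ as $\rho\to\infty$.
\item[(c)] Let $\Omega=\R^n/2\pi\mathbb Z^n$ and $T_x\omega=\omega+x\alpha$, where $\alpha$ has rationally independent entries. Let $V\in C^r(\Omega)$ for an integer $r>\frac n2$. Then $\mu_+$ is a pure jump function of $\rho$, and
\begin{equation*}
\prod_{\rho>0}\T(\rho)=\frac{\e^{-\E V}}{\E\,\e^{-V}}.
\end{equation*}
\end{enumerate}
\end{theo}

By (c), every nonconstant smooth quasi-periodic potential lowers the number variance at some density. Such densities are often dense, see Remark \ref{rem:dense}.

\begin{rem}
If $w$ has period one and $\rho=n$ is an integer, then $\T=1-|\alpha_{n-1}|^2$, where $\alpha_j$ are the Verblunsky coefficients of $w$. For example, if $w$ is the indicator function of $[0,a]+\mathbb Z$, then $\T(1)=1-\big(\frac{\sin\pi a}{\pi a}\big)^2$.

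The coefficient in \eqref{e:count} also occurs in the counting statistics of a quantum point contact with transmission $\T$, see \cite{MA}. Reweighting by $w$ describes a weak density measurement on a Fermi sea as well. In that setting, renormalization group arguments \cite{GWA,SYJ} predict that for free fermions a commensurate pattern is marginal and a weak random pattern is irrelevant. Theorems \ref{theo:2} and \ref{theo:3} agree with these predictions.
\end{rem}

The method also works for $d\ge2$. Let $\Lambda,\Gamma\subset\R^d$ be bounded domains of class $C^1$ and $C^3$ respectively, and replace $K_\rho$ by $P=1_\Gamma(D)$, $D=-\im\nabla$. With unit normals $n_x,n_k$, put
\begin{equation}\label{e:nu}
\lambda_L=L^{d-1}\ln L,\qquad\nu(\d k)=\frac{\d S_k}{(2\pi)^{d+1}}\int_{\partial\Lambda}|n_x\cdot n_k|\,\d S_x,\quad k\in\partial\Gamma.
\end{equation}
We call $\Gamma$ \emph{nonresonant} if
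\begin{equation}\label{e:NR}
\sE\big((\partial\Gamma-k)\setminus\{0\}\big)=0\qquad\text{for $\nu$-almost every }k\in\partial\Gamma.
\end{equation}

\begin{theo}\label{theo:4}
Let $d\ge2$, let $w$ be admissible and let $\Gamma$ be nonresonant. Then there is $\mathfrak f\in L^\infty(\Omega)$ with
\begin{equation*}
\ln\det(I-\gamma P)\big|_{L^2(L\Lambda)}=-\int_{L\Lambda}\mathfrak f(x)\,\d x+\frac{\lambda_L}{2}\int_{\partial\Gamma}\ln^2h_w(\Gamma-k)\,\nu(\d k)+o_1(\lambda_L).
\end{equation*}
For the number $N_L$ of points in $L\Lambda$, the left side of \eqref{e:count} equals $\frac12z^2\nu(\partial\Gamma)\lambda_L+o_1(\lambda_L)$, whatever the weight $w$. A strictly convex $\Gamma$ is nonresonant for every medium.
\end{theo}

For constant $w$ this is the formula conjectured by Widom \cite{W} and proved by Sobolev \cite{S1,S2}. Their result is an input to our proof. Related trace asymptotics are known for matrix valued symbols \cite{BM} and periodic Schr\"odinger operators \cite{PfS}. For ergodic Schr\"odinger operators in the localized regime the logarithm is absent, see \cite{PS}.

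\begin{rem}
We treat $\beta=2$ and potentials which do not depend on $L$. We do not obtain the constant term in \eqref{e:main}, nor the analogue of the transition regime of \cite{BDIK1}.
\end{rem}

\subsection{Outline of the paper}
The weight is only measurable, so the contour deformations of the steepest descent method are not available. In Section \ref{sec:2} we prove instead a trace formula for products of stationary functions, Fourier multipliers and a sharp spatial cutoff. Its key step is that a stationary operator placed between two commutators of the sharp cutoffs may be replaced by its mean. In Section \ref{sec:3} we apply the formula to an interface between two stationary potentials, and we reduce the logarithmic coefficient to a determinant of size one or two. Section \ref{sec:4} expresses the entries of this determinant through the free energy. Appendix \ref{app} contains two elementary facts.

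\section{A trace formula for operators with stationary coefficients}\label{sec:2}

In this section $d\ge1$ and $\Gamma$ is nonresonant. For $d=1$ we take $\Lambda=(0,1)$ and a bounded open interval $\Gamma$. Then $\nu$ gives mass $\frac1{2\pi^2}$ to each endpoint of $\Gamma$, and \eqref{e:NR} means $|\Gamma|\notin\mathcal M$. We write
\begin{equation*}
\chi=1_{L\Lambda}(x),\qquad P=1_\Gamma(D),\qquad C=[\chi,P],
\end{equation*}
and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. Note that $\chi P$ is trace class, $C^*=-C$, $\|C\|\le1$ and $\chi C=C(1-\chi)$.

\subsection{Fibers and symbols}
Let $\mathfrak A$ be the algebra of formal noncommutative polynomials in the letters $a\in L^\infty(\Omega)$, $m\in C_c^\infty(\R^d)$ and $P$. Let $\mathfrak C$ be obtained by adding the letter $\chi$. Substituting $a(x)$ for $a$ and $m(D)$ for $m$ turns such a polynomial into a random operator on $L^2(\R^d)$, which we denote by the same letter.

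Let $\sD=\int q\,\sE(\d q)$. For $A\in\mathfrak A$ and $k\in\R^d$ define an operator $A(k)$ on $\HH$ by the substitutions
\begin{equation*}
a\mapsto a,\qquad m\mapsto m(k+\sD),\qquad P\mapsto\sE(\Gamma-k).
\end{equation*}
This is the usual Bloch decomposition for ergodic operators. Indeed, consider the unitary map $g(\omega,x)\mapsto g(T_{-x}\omega,x)$ of $L^2(\Omega\times\R^d)$, followed by the unitary Fourier transform in $x$. It turns $a(x)$ into $a$ and any bounded multiplier $M(D)$ into $M(k+\sD)$, hence $A$ into $\int^\oplus A(k)\,\d k$. It sends a nonrandom $g$ to $\hat g(k)1$. For such $g$, therefore,
\begin{equation}\label{e:fiber}
\E(g,Ag)=\int(1,A(k)1)\,|\hat g(k)|^2\,\d k,\qquad\E\|Ag\|^2=\int\|A(k)1\|^2\,|\hat g(k)|^2\,\d k.
\end{equation}

By ergodicity, $\sE_0=\sE(\{0\})$ is the projection onto the constants. For $k\in\partial\Gamma$ define $A^\pm(k)$ like $A(k)$, but with $P$ replaced by
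\begin{equation*}
P^+(k)=\sE(\Gamma-k)+\sE_0,\qquad P^-(k)=\sE(\Gamma-k).
\end{equation*}
If $k$ satisfies the condition in \eqref{e:NR}, dominated convergence gives the strong limits
\begin{equation}\label{e:lim}
A(k')\to A^+(k)\quad(k'\to k,\ k'\in\Gamma),\qquad A(k')\to A^-(k)\quad(k'\to k,\ k'\notin\overline\Gamma).
\end{equation}

For the cutoff $\chi$ we borrow the $2\times2$ symbol of Gohberg and Krupnik \cite{GK}. For $k\in\partial\Gamma$ and $0\le t\le1$, let $\pi=\pi_{k,t}$ be the homomorphism from $\mathfrak C$ to the operators on $\C^2\otimes\HH$ given by
\begin{equation*}
\pi(A)=\begin{pmatrix}A^+(k)&0\\0&A^-(k)\end{pmatrix},\qquad\pi(\chi)=\pp_t\otimes I,\quad\pp_t=\begin{pmatrix}t&\sqrt{t(1-t)}\\\sqrt{t(1-t)}&1-t\end{pmatrix}.
\end{equation*}
With $\mathsf q=\operatorname{diag}(1,0)$ and $\mathsf c=[\pp_t,\mathsf q]$ we have
\begin{equation}\label{e:piC}
\pi(C)=\mathsf c\otimes\sE_0,\qquad\mathsf c^*\mathsf c=-\mathsf c^2=t(1-t)I.
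\end{equation}

Let $\mathfrak N\subset\mathfrak C$ be the ideal generated by $\chi^2-\chi$ and all $[\chi,a]$ and $[\chi,m]$. Its elements have symbol zero. By Lemma \ref{lem:A1} they have trace norm $\mathcal O(L^{d-1})$, uniformly in $\omega$. Let $\mathfrak J$ be the linear span of $\mathfrak N$ and all $X_0CX_1CX_2$ with $X_i\in\mathfrak C$. By \eqref{e:piC} the integral
\begin{equation*}
\Theta(Z)=\int_{\partial\Gamma}\int_0^1\tr\pi_{k,t}(Z)\,\frac{\d t}{t(1-t)}\,\nu(\d k)
\end{equation*}
converges absolutely for $Z\in\mathfrak J$.

\begin{prop}\label{prop:trace}
For every $Z\in\mathfrak J$ we have $\tr Z=\Theta(Z)\lambda_L+o_1(\lambda_L)$.
\end{prop}

The proposition applies in particular to $Z=\chi X(1-\chi)Y\chi$ with $X,Y\in\mathfrak C$. This element equals $-\chi[\chi,X][\chi,Y]\chi$ modulo $\mathfrak N$, so it lies in $\mathfrak J$ by the Leibniz rule.

\subsection{The nonrandom case}
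We use the following theorem, due to Widom \cite{W} for $d=1$ (see also \cite{LW}) and to Sobolev \cite{S1,S2} for $d\ge2$. For $m\in C_c^\infty(\R^d)$ and $p=1,2,\dots$,
\begin{equation}\label{e:WS}
\tr\big(\chi m(D)P\chi\big)^p=\frac{|L\Lambda|}{(2\pi)^d}\int_\Gamma m^p\,\d k+\lambda_L\int m^p\,\d\nu\int_0^1\frac{t^p-t}{t(1-t)}\,\d t+o(\lambda_L).
\end{equation}

\begin{lem}\label{lem:det}
Proposition \ref{prop:trace} holds for $Z=CXCY$ if $X$ and $Y$ contain none of the letters $a$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:A1}, the left side of \eqref{e:WS} is $\tr m^p(D)(P\chi P)^p+\mathcal O(L^{d-1})$. Every smooth function agrees on $\overline\Gamma$ with a linear combination of $p$-th powers of functions in $C_c^\infty$. Hence, for smooth $m$ and polynomials $g$ with $g(0)=g(1)=0$,
\begin{equation}\label{e:WS2}
\tr m(D)g(P\chi P)=\lambda_L\int m\,\d\nu\int_0^1\frac{g(t)\,\d t}{t(1-t)}+o(\lambda_L).
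\end{equation}

We may assume that $X$ and $Y$ are words. Moving all smooth multipliers to the left changes $Z$ by $\mathcal O(L^{d-1})$ in trace norm and gives $m(D)Z'$. Here $Z'$ is a combination of words in $\chi$ and $P$, each containing both letters. Cyclic permutation reduces such a word to some $(P\chi P)^p$, with another error $\mathcal O(L^{d-1})$ in the trace. The same word in $\pp_t$ and $\mathsf q$ has trace $t^p$. Thus
\begin{equation*}
\tr Z=\tr m(D)g(P\chi P)+\mathcal O(L^{d-1}),\qquad g(t)=\tr Z'(\pp_t,\mathsf q).
\end{equation*}
By \eqref{e:piC} we have $g(0)=g(1)=0$ and $\tr\pi(Z)=m(k)g(t)$. Now apply \eqref{e:WS2}.
\end{proof}

\subsection{Averaging between two commutators}
For a random operator $X$ depending on $L$, put
\begin{equation*}
|X|_*^2=\limsup_{L\to\infty}\lambda_L^{-1}\,\E\|X\|_2^2 .
\end{equation*}

\begin{lem}\label{lem:AC}
For $A\in\mathfrak A$ we have $|AC|_*^2=\sum_\pm\int\|A^\pm(k)1\|^2\,\nu(\d k)$.
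\end{lem}

\begin{proof}
Let $(g_j)$ be an orthonormal basis of $L^2(\R^d)$ and put $n_L(k)=\lambda_L^{-1}\sum_j|\widehat{Cg_j}(k)|^2$. By \eqref{e:fiber},
\begin{equation*}
\lambda_L^{-1}\E\|AC\|_2^2=\int\|A(k)1\|^2\,n_L(k)\,\d k.
\end{equation*}
Apply Lemma \ref{lem:det} to $\tr m(D)PCC^*$ and $\tr m(D)(1-P)CC^*$, where $m\in C_c^\infty$ or $m=1$. It shows that each of the measures $1_\Gamma n_L\,\d k$ and $(1-1_\Gamma)n_L\,\d k$ converges weakly to $\nu$, with convergence of total mass. The integrand $\|A(k)1\|^2$ is bounded. By \eqref{e:lim} it has limits from inside and from outside $\Gamma$ at $\nu$-almost every boundary point. The claim follows by applying the portmanteau theorem to its upper and lower semicontinuous envelopes on each side.
\end{proof}

\begin{lem}\label{lem:CAC}
For $A\in\mathfrak A$ we have $|CAC|_*^2\le\sum_\pm\int|(1,A^\pm(k)1)|^2\,\nu(\d k)$.
\end{lem}

\begin{proof}
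We first show that for $a\in L^\infty(\Omega)$ with $\E a=0$ and any bounded multiplier $M=M(D)$,
\begin{equation}\label{e:dec}
|CaMC|_*=0.
\end{equation}
Let $\sigma_a=(a,\sE(\cdot)a)$. Computing matrix elements with $\E\,a(x)\overline{a(y)}=\int\e^{\im q\cdot(x-y)}\sigma_a(\d q)$ gives
\begin{equation*}
\E\|CaMC\|_2^2=\int\|C\e^{\im q\cdot x}MC\|_2^2\,\sigma_a(\d q).
\end{equation*}
The integrand is $\mathcal O(\lambda_L)$ uniformly in $q$, so it suffices to show that it is $o(\lambda_L)$ for $\sigma_a$-almost every $q$. Since $\sigma_a(\{0\})=0$, Fubini's theorem and \eqref{e:NR} give $\nu(\partial\Gamma-q)=0$ for $\sigma_a$-almost every $q$. For such a $q$ choose a real $\psi\in C_c^\infty$ with $\psi=1$ on $\partial\Gamma-q$ and $\int\psi^2\,\d\nu\le\varepsilon^2$. Then
\begin{equation*}
C\e^{\im q\cdot x}MC=C\e^{\im q\cdot x}M\,\psi(D)C+C\big(1-\psi(D-q)\big)\,\e^{\im q\cdot x}MC.
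\end{equation*}
By Lemma \ref{lem:AC}, $|\psi(D)C|_*\le\sqrt2\,\varepsilon$. By the same lemma applied to the adjoint, $|C(1-\psi(D-q))|_*=0$. This proves \eqref{e:dec}.

Now approximate the pair of functions $k\mapsto A^\pm(k)1$ to within $\varepsilon$ in $L^2(\nu;\HH)^2$ by finite sums
\begin{equation*}
m_0^\pm(k)+\sum_{j\ge1}m_j^\pm(k)a_j,\qquad m_j^\pm\in C_c^\infty,\quad a_j\in L^\infty(\Omega),\quad\E a_j=0.
\end{equation*}
These sums equal $B^\pm(k)1$ for $B=M_0+\sum_{j\ge1}a_jM_j$, where $M_j=m_j^+P+m_j^-(1-P)$. Lemma \ref{lem:AC} and \eqref{e:dec} give
\begin{equation*}
|CAC|_*\le|(A-B)C|_*+|M_0C|_*\le\varepsilon+\Big(\sum_\pm\int|m_0^\pm|^2\,\d\nu\Big)^{1/2}.
\end{equation*}
The pair $m_0^\pm$ is within $\varepsilon$ of $(1,A^\pm1)$ in $L^2(\nu)^2$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:trace}}
Put $\mathcal E(Z)=\limsup_L\E|\lambda_L^{-1}\tr Z-\Theta(Z)|$. This is a seminorm on $\mathfrak J$. It vanishes on $\mathfrak N$ and is invariant under cyclic permutation of factors. Put also
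\begin{equation*}
[X]=|X|_*+\Big(\int_{\partial\Gamma}\int_0^1\|\pi(X)\|_2^2\,\frac{\d t}{t(1-t)}\,\d\nu\Big)^{1/2}.
\end{equation*}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:CS}
\mathcal E(X_1Y_1X_2Y_2)\le c\,[X_1][X_2],
\end{equation}
where $c$ depends only on bounds for the operator norms of $Y_i$ and $\pi(Y_i)$.

Modulo $\mathfrak N$ we can move every $\chi$ to the left, using $P\chi=\chi P-C$ and $C\chi=(1-\chi)C$. It therefore suffices to treat
\begin{equation*}
Z=\chi^eCA_1CA_2\cdots CA_j,\qquad e\in\{0,1\},\quad j\ge2,\quad A_i\in\mathfrak A.
\end{equation*}

Suppose first that $j\ge3$. Choose $m_i^\pm\in C_c^\infty$ within $\varepsilon$ of $(1,A_i^\pm(k)1)$ in $L^2(\nu)$ and bounded independently of $\varepsilon$. Put $M_i=m_i^+P+m_i^-(1-P)$. By \eqref{e:piC},
\begin{equation*}
\pi(CAC)=\mathsf c\,\operatorname{diag}\big((1,A^+1),(1,A^-1)\big)\,\mathsf c\otimes\sE_0,\qquad A\in\mathfrak A.
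\end{equation*}
Together with Lemma \ref{lem:CAC} this gives $[C(A_i-M_i)C]=\mathcal O(\varepsilon)$.

Replace the $A_i$ by the $M_i$ one at a time. After a cyclic permutation, each difference contains the factor $C(A_i-M_i)C$ and one further factor $C$. (For $i=j$ use $\chi C=C(1-\chi)$.) By \eqref{e:CS}, each difference has $\mathcal E=\mathcal O(\varepsilon)$. The final expression has $\mathcal E=0$ by Lemma \ref{lem:det}. Hence $\mathcal E(Z)=0$.

If $j=2$, write the first factor $C$ as $(C-C_r)+C_r$ with $C_r=C(1+C^2)^r$. Since $C-C_r$ is a combination of $C^3,C^5,\dots$, its contribution is covered by the case $j\ge3$. By Lemma \ref{lem:det} and \eqref{e:piC},
\begin{equation*}
[C_r]^2=8\nu(\partial\Gamma)\int_0^1\big(1-t(1-t)\big)^{2r}\,\d t\to0,\qquad r\to\infty.
\end{equation*}
So \eqref{e:CS} gives $\mathcal E(Z)=0$ again. \qed

\section{Extending \eqref{e:BW} to an interface between two stationary potentials}\label{sec:3}

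For $d\ge2$ we put $K=P$. For $d=1$ we put $b=2\pi\rho$ and $K=1_{(0,b)}(D)$. This operator is conjugate to $K_\rho$ by $\e^{\im\pi\rho x}$, so it gives the same determinants. If $b\notin\mathcal M$, we take $\Gamma=(0,b)$, and again $K=P$.

In the \emph{resonant case} $d=1$, $b\in\mathcal M$, we express $K$ through an auxiliary nonresonant interval. By ergodicity $\sE(\{b\})\HH$ is spanned by one function $u$ with $|u|=1$, and $uM(D)\bar u=M(D-b)$ for every multiplier $M$. Take $\Gamma=(0,b')$ with $b'>b$ and $b'\notin\mathcal M$. Take $\varphi\in C_c^\infty(-\frac b2,\frac b2)$ equal to $1$ near $0$. Then, for a suitable $m\in C_c^\infty$,
\begin{equation}\label{e:res}
K=\varphi P-u\,\varphi P\,\bar u+m\in\mathfrak A,\qquad K^+(0)=\sE\big([0,b)\big),\quad K^-(0)=\sE\big((0,b]\big).
\end{equation}
At the other endpoint $K^+(b')=K^-(b')$, because $\varphi(b')=0$.

In all cases $K\in\mathfrak A$, $\|[\chi,K]\|_2^2=\mathcal O(\lambda_L)$, and the $K^\pm(k)$ are spectral projections of bounded sets.

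\subsection{Separation of the volume term}\label{sec:31}
Let $w_0,w_1$ be admissible. For $0\le\theta\le1$ put
\begin{equation*}
\delta=w_1-w_0,\qquad w_\theta=w_0+\theta\delta,\qquad W_\theta=w_0+\theta\chi\delta.
\end{equation*}

\begin{lem}\label{lem:LS}
For each bounded Borel set $S$ there is $c_S>0$ such that, almost surely, for all $\theta$ and all large $L$,
\begin{equation*}
\int w_\theta|g|^2\ge c_S\|g\|^2,\quad\int W_\theta|g|^2\ge c_S\|g\|^2,\qquad g\in1_S(D)L^2(\R^d).
\end{equation*}
Moreover $\E(w_\theta|\phi|^2)\ge c_S\|\phi\|^2$ for $\phi\in\sE(S)\HH$.
\end{lem}

\begin{proof}
The Logvinenko--Sereda theorem \cite{LS} states the following. If a set $F$ occupies at least a fixed proportion of every cube of a fixed size, then $\int_F|g|^2\ge c\|g\|^2$ for all $g$ with spectrum in $S$. The constant depends only on the proportion, the size and $S$.

For large $L$, every cube of a suitable fixed size contains a cube of side $\ell$ which misses $\partial(L\Lambda)$. By \eqref{e:thick} and the boundedness of the weights, the theorem therefore applies uniformly to the sets $\{w_\theta\ge\eta\}$ and $\{W_\theta\ge\eta\}$ for a small $\eta>0$. This gives the first two bounds.

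For the last bound, apply the first one to a ball $B$ containing $S+k$ for all $|k|<1$. The Bloch decomposition gives the inequality on $\sE(B-k)\HH$ for almost every $k$, and hence on $\sE(S)\HH$.
\end{proof}

For any of these weights $W$ let $G(W)=K(KWK)^{-1}K$, the inverse being taken on the range of $K$. This operator has a bounded continuous kernel. We study
\begin{equation*}
\Delta_L(w_0,w_1)=\det\big(I+\chi\delta\,G(w_0)\big).
\end{equation*}
The determinants in Theorems \ref{theo:1} and \ref{theo:4} are $\Delta_L(1,w)$.

The counting statistics are of the same form. Let $w^R$ equal $w$ for $|x|<R$ and $1$ elsewhere. If $g\ge0$ is bounded and $g-1$ has compact support, then, as in \cite{Bu},
\begin{equation*}
\frac{\langle\prod g(x_j)w^R(x_j)\rangle}{\langle\prod w^R(x_j)\rangle}=\frac{\det(Kgw^RK)}{\det(Kw^RK)}=\det\big(I+(g-1)w^RG(w^R)\big),
\end{equation*}
where the two middle determinants are taken on the range of $K$. Since $w^R\ge\min(w,1)$, the operators $G(w^R)$ are uniformly bounded, and they converge strongly to $G(w)$. Since $K(g-1)wK$ is trace class, the right side tends to $\det(I+(g-1)wG(w))$. Thus $\langle\cdot\rangle_w$ exists and is determinantal, with the projection $\sqrt w\,G(w)\sqrt w$ as its kernel. In particular
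\begin{equation}\label{e:mgf}
\langle\e^{zN_L}\rangle_w=\Delta_L(w,\e^zw).
\end{equation}

Differentiation in $\theta$ gives $\ln\Delta_L=\int_0^1\tr\chi\delta\,G(W_\theta)\,\d\theta$. We split this as
\begin{equation}\label{e:split}
\ln\Delta_L=-\int_{L\Lambda}\mathfrak f(x)\,\d x+\int_0^1\tr Z_\theta\,\d\theta,\qquad\mathfrak f(x)=-\int_0^1\delta(x)\,G(w_\theta)(x,x)\,\d\theta.
\end{equation}
The field $\mathfrak f$ is bounded and stationary. By the resolvent identity,
\begin{equation}\label{e:Z}
Z_\theta=\chi\delta\big(G(W_\theta)-G(w_\theta)\big)\chi=\theta\,\chi\delta\,G(W_\theta)(1-\chi)\delta\,G(w_\theta)\chi.
\end{equation}

Let $M$ be a constant with $M>\|w_0\|_\infty+\|w_1\|_\infty$. For $W=W_\theta$ or $w_\theta$ put $Y=1-W/M$. Lemma \ref{lem:LS} gives $\|KYK\|\le r<1$, so
\begin{equation*}
G(W)=M^{-1}\sum_{n\ge0}K(YK)^n,\qquad\big\|[\chi,K(YK)^n]\big\|_2\le(n+1)r^{n-2}\|[\chi,K]\|_2.
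\end{equation*}
Insert these series into the last expression in \eqref{e:Z}. Each term of the double series lies in $\mathfrak J$. The term with indices $n,n'$ has trace norm at most $c(n+1)(n'+1)r^{n+n'}\lambda_L$.

By the last assertion of Lemma \ref{lem:LS}, the same estimates hold for the symbols, with $t(1-t)$ in place of $\lambda_L$. So $\pi(Z_\theta)$ and $\Theta(Z_\theta)$ are defined by the series. Proposition \ref{prop:trace} and dominated convergence now give
\begin{equation}\label{e:W}
\int_0^1\tr Z_\theta\,\d\theta=\mathcal W\lambda_L+o_1(\lambda_L),\qquad\mathcal W=\int_0^1\Theta(Z_\theta)\,\d\theta.
\end{equation}

\subsection{Reduction to a finite determinant}
Fix $k\in\partial\Gamma$. In the resonant case the endpoint $b'$ contributes nothing, because there $\pi(\chi)$ commutes with $\pi(K)$. At the remaining points the ranges of $K^\pm(k)$ are $\HH_0\oplus\mathcal N^\pm$, where
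\begin{align*}
\HH_0&=\sE(\Gamma-k)\HH,&\mathcal N^+&=\C1,&\mathcal N^-&=\{0\}&&\text{if }K=P,\\
\HH_0&=\sE\big((0,b)\big)\HH,&\mathcal N^+&=\C1,&\mathcal N^-&=\C u&&\text{in the resonant case.}
\end{align*}
Thus the range of $\pi(K)$ is $(\C^2\otimes\HH_0)\oplus\mathcal V$, with $\mathcal V=(e_1\otimes\mathcal N^+)\oplus(e_2\otimes\mathcal N^-)$. For an admissible $w$, let $S_w$ be the operator on $\mathcal N^++\mathcal N^-$ with quadratic form
\begin{equation*}
(\xi,S_w\xi)=\min_{\phi\in\HH_0}\E\big(w|\xi+\phi|^2\big).
\end{equation*}
Let $\mathcal D(t;w,w')>0$ be the determinant of the compression of $\pp_t\otimes S_{w'}+(I-\pp_t)\otimes S_w$ to $\mathcal V$.

\begin{lem}\label{lem:Schur}
With $\mathcal D(t)=\mathcal D(t;w_0,w_1)$,
\begin{equation*}
\int_0^1\tr\pi_{k,t}(Z_\theta)\,\d\theta=\ln\mathcal D(t)-t\ln\mathcal D(1)-(1-t)\ln\mathcal D(0).
\end{equation*}
\end{lem}

\begin{proof}
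Let $\sW$ be a bounded self-adjoint operator on $\C^2\otimes\HH$ which is positive definite on the range of $\pi(K)$. Let $\sG(\sW)$ and $\sG_0(\sW)$ be the inverses of its compressions to that range and to $\C^2\otimes\HH_0$, extended by zero. The Schur complement formula reads
\begin{equation*}
\sG-\sG_0=\Phi\Sigma^{-1}\Phi^*,\qquad\Phi=(I-\sG_0\sW)|_{\mathcal V},\quad\Sigma=\Phi^*\sW\Phi.
\end{equation*}
Under a variation of $\sW$ we have $\dot\Sigma=\Phi^*\dot\sW\Phi$. Hence
\begin{equation}\label{e:var}
\tr\dot\sW(\sG-\sG_0)=(\ln\det\Sigma)^{\displaystyle\cdot}.
\end{equation}

Take $\sW_\theta=\pi(W_\theta)=\pp_t\otimes w_\theta+(I-\pp_t)\otimes w_0$, so that $\partial_\theta\sW_\theta=\pp_t\otimes\delta$. The form of $\Sigma$ is obtained by minimizing over $\C^2\otimes\HH_0$, and this minimization splits along $\pp_t$ and $I-\pp_t$. So $\det\Sigma=\mathcal D(t;w_0,w_\theta)$. For the same reason, $\sG_0(\sW_\theta)$ and $\sG_0(I\otimes w_\theta)$ agree on the range of $\pp_t\otimes I$. By \eqref{e:Z} and \eqref{e:var},
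\begin{equation*}
\tr\pi(Z_\theta)=\partial_\theta\ln\mathcal D(t;w_0,w_\theta)-\tr\big[(\pp_t\otimes\delta)\,(\sG-\sG_0)(I\otimes w_\theta)\big].
\end{equation*}
The operator $(\sG-\sG_0)(I\otimes w_\theta)$ is block diagonal and independent of $t$, so the last term is affine in $t$. Also $\mathcal D(t;w_0,w_0)$ is independent of $t$. The integral over $\theta$ therefore equals $\ln\mathcal D(t)$ plus an affine function of $t$. It vanishes for $t=0$ and $t=1$, since $\pi(Z_\theta)=0$ there.
\end{proof}

\subsection{The coefficient of the logarithm}
Differentiation in $z$ shows that
\begin{equation}\label{e:I1}
\int_0^1\frac{\ln(1-t+t\e^z)-tz}{t(1-t)}\,\d t=\frac{z^2}{2},\qquad z\in\R.
\end{equation}
Adding the cases $z=\pm2v$ and continuing analytically in $v$, we get
\begin{equation}\label{e:I2}
\int_0^1\frac{\ln\big(1+4t(1-t)\sinh^2v\big)}{t(1-t)}\,\d t=4v^2,\qquad v\in[0,\infty)\cup\im\big(0,\tfrac\pi2\big).
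\end{equation}

If $K=P$, then $S_w=h_w(\Gamma-k)$ and $\mathcal D(t)=tS_{w_1}+(1-t)S_{w_0}$. By Lemma \ref{lem:Schur} and \eqref{e:I1},
\begin{equation}\label{e:W1}
\mathcal W=\frac12\int_{\partial\Gamma}\ln^2\frac{h_{w_1}(\Gamma-k)}{h_{w_0}(\Gamma-k)}\,\nu(\d k).
\end{equation}

For $d=1$ put $h_w^-=h_w((0,b))$ and $h_w^+=h_w((0,b])$. In the resonant case the map $\phi\mapsto u\bar\phi$ preserves $\HH_0$ and $|\phi|$, and it exchanges $1$ and $u$. In the basis $1,u$ we therefore have
\begin{equation}\label{e:S}
S_w=\begin{pmatrix}h_w^-&\beta_w\\\bar\beta_w&h_w^-\end{pmatrix},\qquad h_w^+=h_w^--\frac{|\beta_w|^2}{h_w^-},
\end{equation}
for some $\beta_w\in\C$. The second identity comes from minimizing over the coefficient of $u$. Writing $h_i=h^-_{w_i}$ and $\beta_i=\beta_{w_i}$, we find
\begin{align*}
\mathcal D(t)&=\big(th_1+(1-t)h_0\big)\big((1-t)h_1+th_0\big)-t(1-t)|\beta_1-\beta_0|^2\\
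&=h_0h_1+t(1-t)\big((h_1-h_0)^2-|\beta_1-\beta_0|^2\big).
\end{align*}
Since $\mathcal D(\frac12)>0$ and $\nu(\{0\})=\frac1{2\pi^2}$, formula \eqref{e:I2} applies and gives
\begin{equation}\label{e:W2}
\mathcal W=\frac{2v^2}{\pi^2},\qquad\sinh^2v=\frac{(h_1-h_0)^2-|\beta_1-\beta_0|^2}{4h_0h_1}.
\end{equation}

If $b\notin\mathcal M$, then $h_w^+=h_w^-$, and complex conjugation shows $h_w((-b,0))=h_w^-$. Hence \eqref{e:W1} reduces to \eqref{e:W2} with $\beta_i=0$. So \eqref{e:W2} covers all densities.

\subsection{Proof of the expansions}\label{sec:34}
Let $d=1$ and take $(w_0,w_1)=(1,w)$. Then $h_0=1$ and $\beta_0=0$, so \eqref{e:S} and \eqref{e:W2} give
\begin{equation*}
2\cosh2v=2+4\sinh^2v=\frac{1}{h_w^-}+h_w^+.
\end{equation*}
The right side is positive, so $v\in[0,\infty)\cup\im(0,\frac\pi4)$. Equations \eqref{e:split} and \eqref{e:W} now give \eqref{e:main}, with $-\ln h_w^\pm$ in place of $\mu_\pm$. The ergodic theorem shows that $f(\rho)$ exists and equals $\E\,\mathfrak f$.

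Next take $(w_0,w_1)=(w,\e^zw)$, in any dimension. Then $w_\theta=(1+\theta(\e^z-1))w$, so $\mathfrak f(x)=-zw(x)G(w)(x,x)$. The volume term in \eqref{e:split} is thus $z\langle N_L\rangle_w$. Also $S_{w_1}=\e^zS_{w_0}$. For $d=1$, equation \eqref{e:W2} becomes
\begin{equation*}
\sinh^2v=\frac{h_w^+}{h_w^-}\sinh^2\frac z2.
\end{equation*}
By \eqref{e:mgf} this proves \eqref{e:count}, with $h_w^+/h_w^-$ in place of $\T$.

To obtain the variance, let $\Psi(z)$ be the left side of \eqref{e:count}. The variable $N_L$ is distributed as a sum of independent Bernoulli variables, so $|\Psi'''|\le\Psi''$. Therefore
\begin{equation*}
\e^{-|z|}\,\frac{2\Psi(z)}{z^2}\le\Var_wN_L\le\e^{|z|}\,\frac{2\Psi(z)}{z^2}.
\end{equation*}
Divide by $\ln L$, let $L\to\infty$ and then let $z\to0$.

For $d\ge2$, the same two choices of $(w_0,w_1)$ in \eqref{e:W1} give the two expansions of Theorem \ref{theo:4}. Its last assertion is Lemma \ref{lem:A2}. To complete Theorems \ref{theo:1} and \ref{theo:2}, it remains to show that $f$ is convex and $\mu_\pm=-\ln h_w^\pm$.

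\section{The free energy -- proof of Theorem \ref{theo:3}}\label{sec:4}

Let $d=1$. For a bounded Borel set $S$ put $B_S=\sE(S)w\sE(S)+I-\sE(S)$. By Lemma \ref{lem:LS} this operator is positive definite, and
\begin{equation*}
h_w(S)^{-1}=\big(1,B_{S\cup\{0\}}^{-1}1\big),\qquad0\notin S.
\end{equation*}
It follows from strong convergence that
\begin{equation}\label{e:cont}
h_w(S_n)\to h_w(S)\quad\text{if the $S_n$ are uniformly bounded and $1_{S_n}\to1_S$ pointwise.}
\end{equation}

\subsection{The chemical potential}
Let $I$ be a bounded interval. The bounded random operators $A=1_I(D)A1_I(D)$ which are covariant under translations form a von Neumann algebra. It carries the finite trace per unit length
\begin{equation*}
\tau(A)=\E A(0,0)=\frac1{2\pi}\int_I(1,A(k)1)\,\d k,
\end{equation*}
where the second expression comes from \eqref{e:fiber}. Put
\begin{equation}\label{e:F}
F(b)=\tau\big(\ln(KwK)\big)=\frac1{2\pi}\int_0^b\big(1,\ln B_{(0,b)-k}\,1\big)\,\d k,
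\end{equation}
the first logarithm being taken on the range of $K$. This number is unchanged if the interval $(0,b)$ is translated.

For $(w_0,w_1)=(1,w)$, stationarity gives
\begin{equation*}
\E\,\delta(0)G(w_\theta)(0,0)=\tau\big(K\delta\,G(w_\theta)\big)=\partial_\theta\,\tau\big(\ln(Kw_\theta K)\big).
\end{equation*}
By \eqref{e:split}, $f(\rho)=\E\,\mathfrak f=-F(2\pi\rho)$.

Split the band $(-\varepsilon,b)$ into $(-\varepsilon,0)$ and $(0,b)$. Let $R$ be the Schur complement, on the first band, of the compression of $w$ to the whole band. The Fuglede--Kadison determinant \cite{FK} is multiplicative and equals one on unipotent block triangular operators. Hence
\begin{equation*}
F(b+\varepsilon)-F(b)=\tau(\ln R)=\frac1{2\pi}\int_{-\varepsilon}^0\big(1,\ln R(k)\,1\big)\,\d k.
\end{equation*}
For almost every $k\in(-\varepsilon,0)$,
\begin{equation*}
(1,R(k)1)=h_w\big((0,b)-k\big),\qquad(1,R(k)^{-1}1)^{-1}=h_w\Big(\big((-\varepsilon,b)-k\big)\setminus\{0\}\Big).
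\end{equation*}
By Jensen's inequality, $(1,\ln R(k)1)$ lies between the logarithms of these two numbers. By \eqref{e:cont} both numbers tend to $h_w((0,b])$ as $\varepsilon\downarrow0$, uniformly in $k$.

So $F$ is locally Lipschitz with right derivative $\frac1{2\pi}\ln h_w((0,b])$. Since $F(0+)=0$,
\begin{equation*}
f(\rho)=-\int_0^\rho\ln h_w\big((0,2\pi r]\big)\,\d r.
\end{equation*}
The function $H(b)=h_w((0,b])$ is nonincreasing. By \eqref{e:cont} it is right continuous and has left limits $h_w((0,b))$. Thus $f$ is convex and part (a) holds. This also completes the proofs of Theorems \ref{theo:1} and \ref{theo:2}.

For (b), note that $H(0+)=h_w(\emptyset)=\E w$. Next substitute $k=\xi b$ in \eqref{e:F}. For $0<\xi<1$ the operators $B_{(0,b)-\xi b}$ tend strongly to $w$ as $b\to\infty$. If $V$ is bounded, their spectra stay in a compact subset of $(0,\infty)$. Hence $f(\rho)/\rho\to-\E\ln w=\E V$, and convexity gives $\mu_\pm\to\E V$.

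\subsection{Completeness of the staircase}
Assume the hypotheses of (c). The minimizer $1+\phi$ in the definition of $H(b)$ is
\begin{equation*}
\psi_b=H(b)B_{[0,b]}^{-1}1,\qquad\text{and}\quad w\psi_b\perp\sE\big((0,b]\big)\HH.
\end{equation*}
The translations $U_y$ of the torus commute with $\sE$ and fix the function $1$. The map $y\mapsto U_yB_{[0,b]}U_y^{-1}$ is $C^r$ in operator norm and bounded below, uniformly in $b$. So its inverse is $C^r$ with uniform bounds. It follows that $\psi_b$ and $w\psi_b$ are bounded in the Sobolev space $H^r(\Omega)$. In particular, the Fourier coefficients satisfy
\begin{equation*}
\big|\widehat{w\psi_b}(j)\big|\le c(1+|j|)^{-r},\qquad j\in\mathbb Z^n,\quad b>0.
\end{equation*}

Let $0<b_1<b_2$ and $\eta=\psi_{b_1}-\psi_{b_2}\in\sE((0,b_2])\HH$. The orthogonality relations give
\begin{equation*}
H(b_1)-H(b_2)=(\eta,w\eta)=(\eta,w\psi_{b_1})\le\|\eta\|\,\big\|\sE\big((b_1,b_2]\big)w\psi_{b_1}\big\|.
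\end{equation*}
Since $(\eta,w\eta)\ge\|\eta\|^2\min w$, we conclude that
\begin{equation*}
H(b_1)-H(b_2)\le c\sum_{j:\ b_1<j\cdot\alpha\le b_2}(1+|j|)^{-2r}.
\end{equation*}
The sum over all $j\in\mathbb Z^n$ converges because $2r>n$. Also $H\ge\min w>0$. So the Stieltjes measure of $-\ln H$ is dominated by a finite atomic measure, and it is itself purely atomic. By (b) its total mass is $\E V+\ln\E\,\e^{-V}$. This proves (c). \qed

\begin{rem}\label{rem:dense}
Let $V$ be as in Theorem \ref{theo:3}(c), with no vanishing Fourier coefficient, and let $w=\e^{-\varepsilon V}$. For each positive $b\in\mathcal M$ the number $\beta_w$ in \eqref{e:S} is real analytic in $\varepsilon\in\R$, and $|\beta_w|=|\varepsilon\,\E(Vu)|+\mathcal O(\varepsilon^2)$. Hence, for all but countably many $\varepsilon$, we have $\T(\rho)<1$ whenever $2\pi\rho\in\mathcal M$. For $n\ge2$ these densities are dense in $(0,\infty)$.
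\end{rem}

\appendix
\section{Smooth multipliers and convex Fermi surfaces}\label{app}

\begin{lem}\label{lem:A1}
For $m\in C_c^\infty(\R^d)$ we have $\|[\chi,m(D)]\|_1=\mathcal O(L^{d-1})$.
\end{lem}

\begin{proof}
This is standard, cf. \cite{S1}. Let $Q$ be a unit lattice cube and $j\in\mathbb Z^d$. The kernel of $m(D)$ is a Schwartz function of $x-y$. Cut it off smoothly near $Q\times(Q+j)$ and expand it in a Fourier series. This gives $\|1_Qm(D)1_{Q+j}\|_1\le c_p(1+|j|)^{-p}$ for every $p$. The corresponding block of the commutator vanishes unless the convex hull of $Q\cup(Q+j)$ meets $\partial(L\Lambda)$. For fixed $j$ this happens for at most $c(1+|j|)^dL^{d-1}$ cubes $Q$. Sum over $Q$ and $j$.
\end{proof}

\begin{lem}\label{lem:A2}
If $d\ge2$ and $\Gamma$ is strictly convex, then \eqref{e:NR} holds.
\end{lem}

\begin{proof}
Fix $q\ne0$. The points at which $\partial\Gamma$ and $\partial\Gamma-q$ meet transversally form a set of surface measure zero. At a point of tangency the outer normals cannot be equal, by strict convexity. If they are opposite, the two convex bodies lie on opposite sides of the tangent plane and meet only at that point. Hence $\nu(\partial\Gamma-q)=0$.

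By Fubini's theorem, $\sE((\partial\Gamma-k)\setminus\{0\})a=0$ for $\nu$-almost every $k$, for each fixed $a\in\HH$. Let $a$ run through a countable dense set.
\end{proof}

\end{document}
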